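\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Closed Normal Subgroups in Ind-Groups]{A Construction of Closed Normal Subgroups in Ind-Groups with Simple Lie Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Ind-groups were introduced by Shafarevich \cite{S1} \cite{S2} in order to treat the automorphism groups of affine varieties by the methods of algebraic groups. An ind-group has a Lie algebra, and a basic question is how much of the group this algebra controls. A connected complex algebraic group with simple Lie algebra has no closed connected normal subgroups besides $1$ and itself. We show that this fails for ind-groups, already for groups of automorphisms of smooth affine surfaces.

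Let $p\in\C[z]$ have degree $d\ge 2$ and simple roots, and consider the Danielewski surface
\begin{equation}\label{1.1}
D_p=\{(x,y,z)\in\A^3 \mid xy=p(z)\}.
\end{equation}
For $d=2$ this is the smooth affine quadric. Each $u\in x\C[x]$ gives an automorphism $e_u$ of $D_p$ which fixes $x$ and sends $z$ to $z+u(x)$. Exchanging $x$ and $y$ gives another automorphism $f_u$. Let $G_p$ be the group generated by all $e_u$ and $f_u$. By \cite{Da} it is the group $\SAut(D_p)$ generated by all additive one-parameter subgroups. We prove that $G_p$ is a closed connected subgroup of $\Aut(D_p)$ with simple Lie algebra, and that it nevertheless has a chain
\begin{equation}\label{1.2}
G_p\supsetneq G_p^{(1)}\supsetneq G_p^{(2)}\supsetneq\cdots,\qquad \bigcap_k G_p^{(k)}=1,
\end{equation}
of closed connected normal subgroups (Theorem \ref{main}). All of them have the same Lie algebra as $G_p$. For $d\ge3$ the quotients are nilpotent, and the quotient by the closure of the commutator subgroup is $\C^{2d-4}$. We also prove that $G_p$, as a group with its Zariski topology, depends only on $d$.

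In \cite{S2} it is asserted that, in characteristic zero, a closed subgroup of a connected ind-group which has the full Lie algebra is the whole group. This is used there to pass from the simplicity of the Lie algebra of $\SAut(\A^n)$, the group of automorphisms with Jacobian $1$, to the simplicity of that ind-group. Furter and Kraft \cite{FK} found a counterexample to the assertion among the automorphisms of $\A^3$ that fix a coordinate. The Lie algebra in their example is not simple. The criterion ``a simple Lie algebra gives a simple ind-group'' needs the assertion only for normal subgroups, and to our knowledge it has remained undecided. Blanc \cite{B} proved its conclusion for $\SAut(\A^2)$ by a direct method, although this group is not simple as an abstract group \cite{Dv}. By (\ref{1.2}) the criterion is false. Among the smooth surfaces $xy=p(z)$ with $p$ non-constant, the plane ($d=1$) is the only one for which its conclusion holds. We make no claim about $\SAut(\A^n)$ for $n\ge3$.

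The automorphisms of $D_p$ were determined by Makar-Limanov \cite{ML}. The Lie algebra generated by its locally nilpotent vector fields was computed by Kutzschebauch and Leuenberger \cite{KL}. The work closest to ours is that of Leuenberger and Regeta \cite{LR}. They prove that this Lie algebra is simple, and that the ind-group $\Aut(D_p)$ determines $D_p$ while the abstract group in general does not. Our result on the topology lies between these last two statements. Bijective homomorphisms of ind-groups that are not isomorphisms were noticed earlier in \cite{BW}; see also \cite{FK}.

Two easy observations explain the construction. First take the singular surface $xy=z^d$. All $e_u$ and $f_u$ fix its singular point, and the elements with trivial $k$-jet there form a closed normal subgroup. Of course the Lie algebra has corresponding ideals. On a smooth $D_p$ there is no fixed point, and the ideals disappear.

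Second, for $d\ge3$ the group $G_p$ is the free product of $\{e_u\}$ and $\{f_u\}$ (see \cite{LR}). We get a homomorphism to $x\C[x]$ by adding up the $u$'s of all the factors $e_u$ in a word. But its kernel is not closed. Indeed, for $s\to0$,
\begin{equation}\label{1.3}
e_{x/s}\,f_{s^dx}\,e_{-x/s}\longrightarrow e_u,\qquad u \text{ a non-zero multiple of } x^{d-1}.
\end{equation}
A long word can converge while its letters diverge, and the whole problem is to control such limits.

We let a word act on all the surfaces of degree $d$ at once, the singular one included. The main step is to prove that if a family of words converges on one surface, then it converges on all of them, and to the same word. The jets at the singular point can then be carried over to $D_p$. As in \cite{Fu} and \cite{B}, we study limits through automorphisms over a valued field. The argument is a peak reduction on a family of polydiscs, that is, of monomial valuations. Spaces of such valuations were used for tame automorphisms in \cite{LP}.

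Section 2 defines the group that acts on all surfaces of degree $d$. Section 3 proves the statement on limits. In Section 4 we deduce that the topology of $G_p$ depends only on $d$. Section 5 computes the Lie algebra of $G_p$, and Section 6 constructs the subgroups (\ref{1.2}).

\section{A Group Acting on All Danielewski Surfaces of Degree $d$}

We recall the definitions from \cite{FK}. Let $X\subset\A^r$ be a closed complex subvariety. Let $\Aut(X)_{\le m}$ be the set of automorphisms $g$ such that $g$ and $g^{-1}$ are given by polynomials of degree $\le m$. The pairs $(g,g^{-1})$ form a closed subset of a finite dimensional vector space, and we give it the reduced structure. A subset of $\Aut(X)$ is closed if it meets each $\Aut(X)_{\le m}$ in a closed set. The Lie algebra $\Lie H$ of a closed subgroup $H$ is the union of the Zariski tangent spaces at $1$ of the varieties $H\cap\Aut(X)_{\le m}$. A tangent vector is determined by the automorphism $1+\epsilon\theta$ of $\C[X][\epsilon]/(\epsilon^2)$ which it defines. We use this to regard $\Lie H$ as a Lie subalgebra of $\Der\C[X]$.

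Fix $d\ge2$. Let $V$ be the affine space with coordinates $x,y,z$ and $c=(c_1,\dots,c_{d-2})$, and put
\[
P(z)=z^d+\sum_{i=1}^{d-2}c_iz^i,\qquad Q=xy-P(z).
\]
After an affine change of coordinates, $p=z^d+\sum_{i=0}^{d-2}p_iz^i$. We always assume that $p$ has this form and has simple roots. Then $D_p$ is the subvariety of $V$ given by $c_i=p_i$ and $Q=p_0$.

Let $k\supset\C$ be an algebraically closed field. For $u\in xk[x]$ and $\lambda\in k^*$ we define automorphisms of $V$ over $k$ by
\begin{equation}\label{2.1}
\begin{aligned}
e_u(x,y,z,c)&=\Big(x,\ y+\frac{P(z+u(x))-P(z)}{x},\ z+u(x),\ c\Big),\\
t_\lambda(x,y,z,c)&=(\lambda x,\lambda^{-1}y,z,c),\qquad
\sigma(x,y,z,c)=(y,x,z,c),
\end{aligned}
\end{equation}
and $f_u=\sigma e_u\sigma$. We call the $e_u$ and $f_u$ \emph{shears}, and write $G(k)$ for the group they generate. The group $N(k)=\{t_\lambda,\ t_\lambda\sigma\}$ permutes the shears by conjugation, so
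\[
\Gamma(k)=N(k)\,G(k)
\]
is a group. Its elements fix the origin, preserve the functions $Q$ and $c_i$, and have Jacobian $\pm1$. We write $\Gamma,G,N$ for these groups over $\C$. Restriction gives a homomorphism
\[
\rho_p:\Gamma\to\Aut(D_p),\qquad \rho_p(G)=G_p.
\]

If $d=2$, the shears $e_{ax}$ and $f_{ax}$ ($a\in k$) are linear. They form two opposite root subgroups of $SO(Q)$. Hence in this case
\begin{equation}\label{2.2}
SO(Q)(k)\subset G(k),\qquad O(Q)(k)\subset\Gamma(k).
\end{equation}

For $\xi,\zeta\in k^*$ we will also use the dilation
\begin{equation}\label{2.3}
\delta_{\xi,\zeta}(x,y,z,c)=\big(\xi x,\ \zeta^d\xi^{-1}y,\ \zeta z,\ (\zeta^{d-i}c_i)_i\big).
\end{equation}
It normalizes $N(k)$, and
\begin{equation}\label{2.4}
\delta_{\xi,\zeta}^{-1}\,e_u\,\delta_{\xi,\zeta}=e_{\zeta^{-1}u(\xi x)} .
\end{equation}
The same formula holds for $f_u$ with $\zeta^d\xi^{-1}$ in place of $\xi$ on the right. So the dilations normalize $G(k)$ and $\Gamma(k)$.

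We give $\Gamma$ the topology induced from $\Aut(V)$.

\begin{lemma}\label{Gclosed}
$G$ is closed in $\Gamma$.
\end{lemma}

\begin{proof}
For $w\in\Gamma$ let $L(w)\in GL_3(\C)$ be the linear part at the origin of the restriction of $w$ to $\{c=0\}$. If $d\ge3$, let $H$ be the group of maps $(x,y,z)\mapsto(x,y,z+ax+by)$. If $d=2$, let $H=SO(Q)$. Then $L(G)\subset H$. The group $N\cap L^{-1}(H)$ is trivial for $d\ge3$, and it lies in $G$ for $d=2$ by (\ref{2.2}). Therefore $G=L^{-1}(H)$.
\end{proof}

\section{Polydiscs and an Integrality Theorem}

Let $K=\bigcup_r\C((s^{1/r}))$ be the field of Puiseux series with its absolute value, and let $\cO$ be its valuation ring. A bar denotes reduction to the residue field $\C$. The Gauss norm $\|F\|$ of a polynomial over $K$ is the largest absolute value of a coefficient. It is multiplicative. We call a polynomial map \emph{integral} if its coefficients lie in $\cO$. Put
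\[
\Gamma_0=\{w\in\Gamma(K)\mid w\text{ is integral and }\bar w\in\Gamma\}.
\]
For $w\in\Gamma_0$ the map $F\mapsto F\circ w$ preserves the Gauss norm, because $\bar w$ is an automorphism. Hence $w^{-1}$ is integral, and $\Gamma_0$ is a group. We will show that membership in $\Gamma_0$ can be tested on a single surface $D_p$.

Let $B_0=V(\cO)$. By a \emph{polydisc} we mean a set $B=\delta(B_0)$, where $\delta=\delta_{\xi,\zeta}$ with $\xi,\zeta\in K^*$. It is given by
\[
|x|\le X,\qquad |y|\le Y,\qquad |z|\le Z,\qquad |c_i|\le Z^{d-i},
\]
with the radii $X=|\xi|$, $Z=|\zeta|$ and $Y=Z^d/X$. We put
\[
\Gamma_B=\delta\,\Gamma_0\,\delta^{-1}.
\]
The \emph{reduction in $B$} of a point $v\in B$ is $\overline{\delta^{-1}v}$, and that of $h\in\Gamma_B$ is $h_B=\overline{\delta^{-1}h\delta}\in\Gamma$. The group $\Gamma_B$ does not depend on the choice of $\delta$. Another choice changes the reductions by a dilation over $\C$, which will not matter.

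We call a polydisc $B'$ an \emph{enlargement} of $B$ if $Z'>Z$ and either $X'=X$ or $Y'=Y$. Then $B\subset B'$. The reduction of $B$ in $B'$ is the $x$-axis in the first case and the $y$-axis in the second. We call it the \emph{axis} of the enlargement. An element $h\in\Gamma_{B'}$ \emph{bends} this axis if its image under $h_{B'}$ is neither the $x$-axis nor the $y$-axis.

Given $B$ and a shear $e_u$, take $X'=X$ and $Z'=\max(Z,\|u(\xi x)\|)$. By (\ref{2.4}) we have $e_u\in\Gamma_{B'}$. The shears $f_u$ are treated in the same way with $Y'=Y$. Thus
\begin{equation}\label{3.1}
\text{every shear lies in }\Gamma_{B'},\text{ with }B'=B\text{ or }B'\text{ an enlargement of }B.
\end{equation}

The next lemma lets us go back to a smaller polydisc.

\begin{lemma}\label{shrink}
Let $B'$ be an enlargement of $B$ with axis $\ell$, and let $h\in\Gamma_{B'}$ satisfy $h_{B'}(\ell)=\ell$. Then either $h\in\Gamma_B$, or there is an enlargement $B''$ of $B$ such that $h$ lies in $\Gamma_{B''}$ and bends its axis.
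\end{lemma}

\begin{proof}
After conjugating by $\sigma$ if necessary, and by a dilation, we may assume that $\ell$ is the $x$-axis and $B'=B_0$. Then $X=1$ and $Z<1$. Write $h=(h_1,h_2,h_3,c)$, and
\[
h_3\equiv F(x)+\alpha(x)z \mod (y,c,z^2),\qquad F,\alpha\in\cO[x].
\]
We have $F(0)=0$. Since $\bar h$ induces an automorphism of $\ell$ that fixes $0$, we have $\|F\|<1$ and $\bar h_1(x,0,0,0)=\lambda x$ with $\lambda\in\C^*$.

Choose $\zeta\in K$ with $|\zeta|=\max(Z,\|F\|)<1$. Put $\delta=\delta_{1,\zeta}$, $B''=\delta(B_0)$ and $g=\delta^{-1}h\delta=(g_1,g_2,g_3,c)$. Then $g_1$ is integral and $\bar g_1=\lambda x$. The dilation $\delta$ multiplies each of $y$, $c_i$, $z^2$ by a power $\zeta^j$ with $j\ge2$. Hence $g_3=\zeta^{-1}h_3\circ\delta$ is integral, and
\[
\bar g_3=u(x)+\bar\alpha(x)z,\qquad u=\overline{\zeta^{-1}F}\in x\C[x].
\]
Since $g$ preserves $Q$, we have $g_1g_2=Q+P(g_3)$. As $\|g_1\|=1$, it follows that $g_2$ is integral and
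\begin{equation}\label{3.2}
\lambda x\,\bar g_2=xy+P(u+\bar\alpha z)-P(z).
\end{equation}
These formulas show that the Jacobian of $\bar g$ is $\bar\alpha$. So $\bar\alpha=\pm1$.

If $\bar\alpha=1$, then $\bar g=t_\lambda e_u$. If $\bar\alpha=-1$, then (\ref{3.2}) at $x=0$ gives $P(-z)=P(z)$. For $d\ge3$ this is excluded by the term $c_1z$. For $d=2$ we get $\bar g=t_\lambda e_u\iota$ with $\iota(x,y,z)=(x,y,-z)$, and $\iota\in\Gamma$ by (\ref{2.2}). In all cases $\bar g\in\Gamma$, so $h\in\Gamma_{B''}$.

If $|\zeta|=Z$, then $B''=B$. Otherwise $B''$ is an enlargement of $B$ and $u\neq0$. Then $z$ does not vanish identically on $\bar g(\ell)$, so $h$ bends the axis.
\end{proof}

We now define \emph{admissible pairs} $(g,B)$ and their depth by induction. The pairs of depth $0$ are the $(g,B_0)$ with $g\in\Gamma_0$. The pairs of depth $j+1$ are the $(hg,B')$, where $(g,B)$ is admissible of depth $j$, $B'$ is an enlargement of $B$, and $h\in\Gamma_{B'}$ bends its axis. We call $w\in\Gamma(K)$ \emph{good} if $(\nu w,B)$ is admissible for some $\nu\in N(K)$ and some $B$.

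\begin{lemma}\label{good}
Every element of $\Gamma(K)$ is good.
\end{lemma}

\begin{proof}
Consider the following statements about all admissible pairs $(g,B)$ of depth $j$.
\begin{itemize}
\item[$(a_j)$] If $h\in\Gamma_B$, then $hg$ is good.
\item[$(b_j)$] If $B'$ is an enlargement of $B$ and $h\in\Gamma_{B'}$, then $hg$ is good.
\end{itemize}
Statement $(a_0)$ holds because $\Gamma_0$ is a group.

We show that $(a_j)$ implies $(b_j)$. If $h$ bends the axis $\ell$, then $(hg,B')$ is admissible. Suppose it does not, and write $B'=\delta(B_0)$. The element $\delta\sigma\delta^{-1}$ lies in $N(K)\cap\Gamma_{B'}$, and its reduction exchanges the two axes. Multiplying $h$ on the left by this element if necessary, we may assume $h_{B'}(\ell)=\ell$. By Lemma \ref{shrink}, either $h\in\Gamma_B$ and $(a_j)$ applies, or $(hg,B'')$ is admissible.

Next, $(b_j)$ implies $(a_{j+1})$. A pair of depth $j+1$ has the form $(h'g',B)$, where $h'\in\Gamma_B$ and $B$ is an enlargement of the polydisc of a pair $(g',\cdot)$ of depth $j$. We apply $(b_j)$ to that pair and to $hh'\in\Gamma_B$. So $(a_j)$ and $(b_j)$ hold for all $j$.

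Now let $(\nu w,B)$ be admissible and let $e$ be a shear. Then $\nu e\nu^{-1}$ is a shear. By (\ref{3.1}) and what we have just proved, $\nu ew=(\nu e\nu^{-1})\nu w$ is good, and so is $ew$. Thus the set of good elements contains $1$ and is stable under left multiplication by shears and by $N(K)$.
\end{proof}

Let $\Omega=D_p(\C)$, viewed as a subset of $B_0$.

\begin{lemma}\label{spread}
Let $(g,B)$ be admissible. Then $g\Omega\subset B$, and each of $x,y,z$ takes infinitely many values on the reduction of $g\Omega$ in $B$.
\end{lemma}

\begin{proof}
In depth $0$ the reduction is $\bar g\Omega=\Omega$, and the claim is clear. Assume it for $(g,B)$, and consider a pair $(hg,B')$ of the next depth, with axis $\ell$. The reduction of $g\Omega$ in $B'$ is an infinite subset of $\ell$. So $hg\Omega\subset B'$, and its reduction is an infinite subset of the curve $h_{B'}(\ell)$.

This curve lies in $\{c=0,\ Q=0\}$. It is therefore parametrized by polynomials $x(\tau),y(\tau),z(\tau)$ that vanish at $\tau=0$ and satisfy $xy=z^d$. If $z(\tau)$ were zero, then $x(\tau)$ or $y(\tau)$ would be zero, and the curve would be one of the two axes. Hence all three polynomials are non-zero. They vanish at $0$, so they are non-constant.
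\end{proof}

\begin{theorem}\label{integral}
Let $w\in\Gamma(K)$ and suppose that $w\Omega\subset B_0$. Then $w\in\Gamma_0$.
\end{theorem}

\begin{proof}
By Lemma \ref{good} there is an admissible pair $(g,B)$ with $g=\nu w$, $\nu\in N(K)$. Since $\nu$ preserves $z$, we have $|z|\le1$ on $g\Omega$. By Lemma \ref{spread}, $g\Omega$ contains a point with $|z|=Z$. A pair of positive depth has $Z>1$. So the depth is $0$, and $g\in\Gamma_0$.

On $g\Omega$ both $|x|$ and $|y|$ attain the value $1$, while on $\nu^{-1}g\Omega$ both are at most $1$. Hence $\nu=t_\lambda$ or $\nu=t_\lambda\sigma$ with $|\lambda|=1$. Thus $\nu\in\Gamma_0$, and $w\in\Gamma_0$.
\end{proof}

\section{The Topology of $G_p$}

We use two standard facts about complex affine varieties.
\begin{itemize}
\item[(A)] A variety that is the union of an increasing sequence of constructible subsets equals one of them.
\item[(B)] If $M\to S$ is a morphism and $v$ lies in the closure of its image, then some point of $M(K)$ maps to a point of $S(\cO)$ with reduction $v$.
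\end{itemize}

\begin{lemma}\label{inj}
The homomorphism $\rho_p:\Gamma\to\Aut(D_p)$ is injective.
\end{lemma}

\begin{proof}
Let $\rho_p(w)=1$. For every $\lambda\in K^*$ the element $t_\lambda wt_\lambda^{-1}$ acts trivially on $D_p(K)$, so it is integral by Theorem \ref{integral}. Its coefficients are those of $w$ multiplied by integer powers of $\lambda$. Hence only the power $\lambda^0$ occurs, and $w$ commutes with all $t_\lambda$.

The kernel is normal, so $w$ also commutes with $e_ut_2e_u^{-1}t_2^{-1}=e_{u(x)-u(x/2)}$. Hence it commutes with every $e_u$. The one-parameter groups $e_{ax}$ and $e_{ax^2}$ are generated by the vector fields $\theta=x\partial_z+P'(z)\partial_y$ and $x\theta$. Both are preserved by $w$, so $x\circ w=x$. In the same way $y\circ w=y$.

It follows that $z\circ w=az+b(x,y,c)$ with $a\in\C^*$, and that $P(az+b)=P(z)$. The coefficient of $z^{d-1}$ gives $b=0$. Finally $\theta(z\circ w)=(\theta z)\circ w=x$ gives $a=1$.
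\end{proof}

Let $M_n$ be the affine variety of tuples $(\nu,u_1,\dots,u_{2n})$ with $\nu\in N$, $u_i\in x\C[x]$ and $\deg u_i\le n$. Let $W_n\subset\Gamma$ be the image of the morphism
\begin{equation}\label{4.1}
M_n\to\Aut(V),\qquad(\nu,u_1,\dots,u_{2n})\mapsto \nu\, e_{u_1}f_{u_2}\cdots e_{u_{2n-1}}f_{u_{2n}}.
\end{equation}
The sets $W_n$ increase, and their union is $\Gamma$.

\begin{lemma}\label{bounded}
For every $m$ there is an $n$ with $\rho_p(\Gamma)\cap\Aut(D_p)_{\le m}\subset\rho_p(W_n)$.
\end{lemma}

\begin{proof}
By Makar-Limanov's theorem \cite{ML}, $\Aut(D_p)$ is generated by $\rho_p(\Gamma)$ and the maps $(x,y,z)\mapsto(x,a^dy,az)$, where $a\in\C^*$ satisfies $p(az)=a^dp(z)$. These maps form a finite group, since $p\ne z^d$, and they normalize $\rho_p(\Gamma)$. So $\rho_p(\Gamma)$ has finite index. Choose coset representatives $g_1=1,g_2,\dots,g_r$. By (A), $\Aut(D_p)_{\le m}$ is contained in $\bigcup_j g_j\rho_p(W_n)$ for some $n$. Now intersect with $\rho_p(\Gamma)$.
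\end{proof}

\begin{theorem}\label{homeo}
The map $\rho_p$ is a homeomorphism of $\Gamma$ onto a closed subgroup of $\Aut(D_p)$. In particular $G_p$ is closed in $\Aut(D_p)$. If $q$ is another polynomial of degree $d$ with simple roots, then $\rho_q\rho_p^{-1}:G_p\to G_q$ is a group isomorphism and a homeomorphism.
\end{theorem}

\begin{proof}
Restriction to $D_p$ is a morphism on the closed subgroup of $\Aut(V)$ that preserves $Q$ and $c$. So $\rho_p$ is continuous. By Lemmas \ref{Gclosed} and \ref{inj}, it remains to prove that $\rho_p(C\cap\Gamma)$ is closed in $\Aut(D_p)$ whenever $C\subset\Aut(V)$ is closed.

Let $v$ be in the closure of $\rho_p(C\cap\Gamma)\cap\Aut(D_p)_{\le m}$. By Lemmas \ref{inj} and \ref{bounded} this set lies in $\rho_p(C\cap W_n)$ for some $n$. Apply (B) to the preimage of $C$ in $M_n$, which is a closed subvariety. We obtain $w\in\Gamma(K)$ which is a $K$-point of $C\cap\Aut(V)_{\le m'}$ for some $m'$, and whose restriction to $D_p$ is defined over $\cO$ and reduces to $v$. In particular $w\Omega\subset B_0$.

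By Theorem \ref{integral}, $w$ and $w^{-1}$ are integral and $\bar w\in\Gamma$. As $C$ is closed, $\bar w\in C$. Hence $v=\rho_p(\bar w)\in\rho_p(C\cap\Gamma)$.
\end{proof}

The map $\rho_p^{-1}$ is also algebraic on every family with normal base.

\begin{prop}\label{normalbase}
Let $S$ be a normal variety and $\varphi:S\to G_p$ a morphism. Then $\rho_p^{-1}\varphi:S\to\Aut(V)$ is a morphism.
\end{prop}

\begin{proof}
We may take $S$ affine and irreducible. By Lemma \ref{bounded}, $\varphi(S)\subset\rho_p(W_n)$ for some $n$. The graph $\Delta$ of $\rho_p^{-1}\varphi$ is the image of the fibre product of $S$ and $M_n$ over $\Aut(D_p)$. By (B), a point of its closure is the reduction of a pair $(a,w)$ with $a\in S(\cO)$, $w\in\Gamma(K)$ and $w|_{D_p}=\varphi(a)$. Theorem \ref{integral} gives $\bar w\in\Gamma$, so $\Delta$ is closed.

Let $\Delta'$ be an irreducible component of $\Delta$ that dominates $S$. By (B), every point of $S$ is of the form $\bar a$ with $(a,w)\in\Delta'(K)$ and $a\in S(\cO)$. The fibre product maps onto $\Delta$, so $w\in\Gamma(K)$. By Theorem \ref{integral} again, $w\in\Gamma_0$, and then $(\bar a,\bar w)\in\Delta'$. Thus $\Delta'\to S$ is bijective. It is an isomorphism by Zariski's main theorem.
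\end{proof}

\section{The Lie Algebra of $G_p$}

We regard $A=\C[D_p]$ as a subring of $\C[x^{\pm1},z]$, with $y=x^{-1}p$. Then $A=\bigoplus_{n\in\mathbb Z}A_n$, where $A_n=x^n\C[z]$ and $A_{-n}=x^{-n}p^n\C[z]$ for $n\ge0$. The formula
\begin{equation}\label{5.1}
\{x^ma,x^nb\}=x^{m+n}(m\,ab'-n\,a'b),\qquad a,b\in\C[z],\ m,n\in\mathbb Z,
\end{equation}
defines a Poisson bracket. It preserves $A$, since $\{x,z\}=x$, $\{y,z\}=-y$ and $\{x,y\}=p'$. Exchanging $x$ and $y$ reverses its sign. We write $\ad h=\{h,\cdot\}$. For $h\in x\C[x]$ the pull-back by the shear $e_{xh'(x)}$ is $\exp(\ad h)$. The shears $f_u$ arise likewise from $h\in y\C[y]$.

Put
\begin{equation}\label{5.2}
\fs=(p\,\C[z])'\oplus\bigoplus_{n\ne0}A_n .
\end{equation}
By (\ref{5.1}), $\{x^na,x^{-n}b\}=n(ab)'$. Hence $\{A,A\}\subset\fs$, and $\fs$ is a Lie algebra. It contains no non-zero constant, because $d\ge2$. So $\ad$ is injective on $\fs$.

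Proposition \ref{simple} below goes back to \cite{KL} and \cite{LR}. We include a short proof, which rests on the following lemma.

\begin{lemma}\label{descent}
Let $J\subset\fs$ be a subspace that contains $A_n$ for all large $n$. Suppose that $J$ is stable under $\ad y^j$ for all $j\ge1$, and under $\ad A_{-k}$ for some $k\ge1$. Then $J$ contains $(p\,\C[z])'$ and all $A_n$ with $n\ge1$.
\end{lemma}

\begin{proof}
Let $r\ge1$ and assume $A_n\subset J$ for $n>r$. Put $J_r=\{a\in\C[z]\mid x^ra\in J\}$. For $j\geq 1$ we have
\begin{equation}\label{5.3}
\{x^{r+j}a,\,x^{-j}b\}=x^r\big((r+j)ab'+ja'b\big).
\end{equation}
Take $j=k$ and $b\in p^k\C[z]$. The values of (\ref{5.3}) at $(a,zb)$ and at $(za,b)$ differ by $rx^rab$. So $p^k\C[z]\subset J_r$.

Suppose $p^j\C[z]\subset J_r$ for some $j\ge1$. Then (\ref{5.3}) with $b=p^j$ gives $p^{j-1}p'\,\C[z]\subset J_r$. Since $p$ and $p'$ are coprime, $p^{j-1}\C[z]\subset J_r$. By descending induction on $j$ we get $A_r\subset J$, and by descending induction on $r$ this holds for all $r\ge1$. Finally $(pa)'=\{xa,y\}\in J$.
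\end{proof}

\begin{prop}\label{simple}
The Lie algebra $\fs$ is generated by the elements $x^m,y^m$ $(m\ge1)$, and it is simple.
\end{prop}

\begin{proof}
Let $J$ be the subalgebra generated by these elements. It contains $\{x^{r+k},y^k\}=(r+k)x^r(p^k)'$ for $r\ge0$, $k\ge1$. Since $\{x,x^ra\}=x^{r+1}a'$, it contains $x^r(p^k)^{(j)}$ for $1\le j\le r+1$. For $k\ge1$ and $1\le j\le d$, the degrees $kd-j$ run through all non-negative integers. So $A_r\subset J$ for $r\ge d-1$, and by symmetry $A_{-r}\subset J$. Lemma \ref{descent} and its mirror image give $J=\fs$.

Now let $J$ be a non-zero ideal. The operator $\ad x$ is locally nilpotent on $A$ with kernel $\C[x]$. So $J$ contains some $h\in x\C[x]$ of degree $m\ge1$. The expression $\exp(\tau\ad y)\,x=p(z-\tau y)/y$ has degree $d$ in $\tau$, with leading coefficient $\pm y^{d-1}$. Hence $(\ad y)^{md}h$ is a non-zero multiple of $y^{m(d-1)}$. So $J$ contains a positive power of $y$, and by symmetry a positive power $x^l$ of $x$. From $\{x^l,x^na\}=lx^{l+n}a'$ we get $A_n\subset J$ for $n>l$. Again Lemma \ref{descent} and its mirror image give $J=\fs$.
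\end{proof}

The varieties $G_p\cap\Aut(D_p)_{\le m}$ may be singular at $1$. So we still have to check that their tangent spaces do not exceed $\ad\fs$.

\begin{theorem}\label{lie}
$\Lie G_p=\ad\fs$. In particular $\Lie G_p$ is simple.
\end{theorem}

\begin{proof}
The Lie algebra $\Lie G_p$ contains $\ad x^m$ and $\ad y^m$, so it contains $\ad\fs$.

For the converse, let $S=G_p\cap\Aut(D_p)_{\le m}$, and let $\psi$ be a linear form on $\Der A$ that vanishes on $\ad\fs$. We show that $\psi$ vanishes on the tangent space of $S$ at $1$. Let $(R,\fm)$ be the completed local ring of $S$ at $1$. It is reduced, because $S$ is. The tautological automorphism $\gamma$ of $A\otimes R$ is the identity modulo $\fm$. Modulo each $\fm^j$ its logarithm is therefore an element of $\Der A\otimes\fm/\fm^j$. Applying $\psi$ and passing to the limit, we get an element $a=\psi(\log\gamma)\in\fm$. Its class in $\fm/\fm^2$ is the restriction of $\psi$ to the tangent space. We prove that $a=0$.

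If $a\ne0$, then $a$ is not nilpotent, so it avoids some prime ideal $\mathfrak p$ with $\dim R/\mathfrak p=1$. Normalizing $R/\mathfrak p$, we get a local homomorphism $\phi:R\to\C[[s]]$ with $\phi(a)\ne0$. Let $\gamma_s$ be the image of $\gamma$. It is a $K$-point of $S$. By (A), $S$ is covered by the image of the subvariety $\{\nu=1\}$ of some $M_n$. This remains true over the algebraically closed field $K$. So $\gamma_s$ is a product of automorphisms $\exp(\ad h)$ with $h\in xK[x]$ or $h\in yK[y]$.

Let a dot denote $d/ds$. The logarithmic derivative of such a factor is $\ad\dot h$, and conjugation by it preserves $\ad\fs\otimes K$. Hence $\gamma_s^{-1}\dot\gamma_s\in\ad\fs\otimes K$. As $\gamma_s$ is defined over $\C[[s]]$, we get
\[
\gamma_s^{-1}\dot\gamma_s\in\ad\fs\otimes\C[[s]].
\]
Write $\log\gamma_s=\sum_{j\ge1}\theta_js^j$. The coefficient of $s^{j-1}$ in $\gamma_s^{-1}\dot\gamma_s$ is $j\theta_j$ plus a Lie polynomial in $\theta_1,\dots,\theta_{j-1}$. By induction all $\theta_j$ lie in $\ad\fs$. Thus $\phi(a)=\sum_j\psi(\theta_j)s^j=0$, a contradiction.
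\end{proof}

\section{Closed Normal Subgroups}

The group $G$ acts on the subspace $\{c=0\}=\A^3$ of $V$ and fixes the origin. For $k\ge1$ we put
\begin{equation}\label{6.1}
G^{(k)}=\{w\in G \;\mid\; w|_{c=0}\equiv \mathrm{id}\ \bmod (x,y,z)^{k+1}\},\qquad G_p^{(k)}=\rho_p(G^{(k)}).
\end{equation}
The origin lies on the singular surface $xy=z^d$ and not on $D_p$. It is Theorem \ref{homeo} that makes (\ref{6.1}) a closed condition on automorphisms of $D_p$.

\begin{theorem}\label{main}
Let $p$ have degree $d\ge2$ and simple roots. Then $G_p$ is a closed connected subgroup of $\Aut(D_p)$, and its Lie algebra is simple. The groups $G_p^{(k)}$ form a strictly decreasing sequence of proper closed connected normal subgroups of $G_p$ with trivial intersection, and
\[
\Lie G_p^{(k)}=\Lie G_p\qquad\text{for all }k .
\]
If $d\ge3$, all the quotients $G_p/G_p^{(k)}$ are nilpotent.
\end{theorem}

\begin{proof}
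By Theorems \ref{homeo} and \ref{lie}, $G_p$ is closed and has simple Lie algebra. A product of shears is joined to $1$ by multiplying all the $u$'s by a common parameter. So $G_p$ is connected.

The group $G^{(k)}$ is the kernel of the action of $G$ on $\C[x,y,z]/(x,y,z)^{k+1}$, so it is closed and normal in $G$. By Theorem \ref{homeo}, $G_p^{(k)}$ is closed and normal in $G_p$. For $d\ge3$ the linear parts of the elements of $G$ are unipotent. Then $G$ acts on this finite dimensional algebra by unipotent operators, and $G/G^{(k)}$ is nilpotent.

By (\ref{2.1}), $e_{x^j}$ lies in $G^{(k)}$ exactly when $j>k$. So the subgroups are proper and strictly decreasing. An element of all the $G^{(k)}$ acts trivially on $\{c=0\}$, which contains the surface $D_{z^d-1}$. It is therefore trivial by Lemma \ref{inj}.

To see that $G^{(k)}$ is connected, write $w\in G^{(k)}$ as a product of shears. For $\tau\in\C$ let $w_\tau$ be the product obtained by replacing each $u(x)$ by $\tau^{-2}u(\tau^dx)$, which is a polynomial in $\tau$. For $\tau\ne0$, (\ref{2.4}) shows that $w_\tau$ is the conjugate of $w$ by $\delta_{\tau^d,\tau^2}$. Hence $w_\tau\in G^{(k)}$. If $d\ge3$, every factor of $w_0$ is trivial. If $d=2$, then $w_0$ is the linear part of $w$, which is trivial too. So $w_\tau$ joins $1$ to $w$ in $G^{(k)}$.

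Finally, $\Lie G_p^{(k)}$ contains $\ad x^{k+1}$. It is stable under conjugation by $\exp(\tau\ad x^m)$ and $\exp(\tau\ad y^m)$, hence under the brackets with $\ad x^m$ and $\ad y^m$. By Proposition \ref{simple} it is a non-zero ideal of $\ad\fs$, so it equals $\ad\fs$.
\end{proof}

We finish by showing that limits like (\ref{1.3}) account exactly for the closure of the commutator subgroup.

\begin{prop}\label{abel}
For $d\ge3$ the closure of $[G_p,G_p]$ is $G_p^{(d-2)}$, and $G_p/G_p^{(d-2)}\cong\C^{2d-4}$.
\end{prop}

\begin{proof}
On $\{c=0\}$ and modulo $(x,y,z)^{d-1}$, the shears $e_u$ and $f_u$ become $(x,y,z+u(x))$ and $(x,y,z+u(y))$. These commute, and we obtain a surjective homomorphism
\begin{equation}\label{6.2}
\chi:G_p\to\big(x\C[x]/x^{d-1}\C[x]\big)^2\cong\C^{2d-4},\qquad\chi(e_u)=(u,0),\quad\chi(f_u)=(0,u),
\end{equation}
with kernel $G_p^{(d-2)}$. This kernel is closed, so it contains the closure $H$ of $[G_p,G_p]$. Note that $H$ is a normal subgroup.

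Let $u\in x\C[x]$ and $a\in\C$. The element
\[
h_\tau=a\,\tau^d\,p(z+u/\tau)/x
\]
lies in $A[\tau]$, and $h_0=au^d/x$. For $\tau\ne0$ it is the pull-back of $a\tau^dy$ by $e_{u/\tau}$. So $\ad h_\tau$ is locally nilpotent on $A[\tau]$, and
\[
\exp(\ad h_\tau)\exp(-a\tau^d\ad y)
\]
is a family of automorphisms, polynomial in $\tau$, which consists of commutators of $G_p$ for $\tau\ne0$. Hence the shear $\exp(\ad h_0)$ lies in $H$.

By polarization the elements $u^d/x$ span $x^{d-1}\C[x]$. So $H$ contains $e_v$, and likewise $f_v$, for all $v\in x^{d-1}\C[x]$. Every element of $G_p$ is therefore congruent modulo $H$ to some $e_uf_v$ with $\deg u,\deg v\le d-2$. Such a product lies in $\ker\chi$ only if $u=v=0$. Thus $H=\ker\chi$.
\end{proof}

By Theorem \ref{homeo} and Proposition \ref{normalbase}, the homomorphism $\chi$ is continuous, and it is algebraic on every family of automorphisms with normal base. It is not a morphism of ind-groups. If it were, its differential would vanish on $\Lie G_p^{(d-2)}=\Lie G_p$, whereas $\chi(e_{\tau x})=(\tau x,0)$.

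\begin{thebibliography}{BW}

\bibitem[B]{B} J. Blanc, Topological simplicity of the group of automorphisms of the affine plane, preprint, 2024.

\bibitem[BW]{BW} Yu. Berest and G. Wilson, Automorphisms and ideals of the Weyl algebra, Math. Ann. 318 (2000), 127--147.

\bibitem[Da]{Da} D. Daigle, On locally nilpotent derivations of $k[X_1,X_2,Y]/(\varphi(Y)-X_1X_2)$, J. Pure Appl. Algebra 181 (2003), 181--208.

\bibitem[Dv]{Dv} V. I. Danilov, Non-simplicity of the group of unimodular automorphisms of an affine plane, Mat. Zametki 15 (1974), 289--293.

\bibitem[FK]{FK} J.-P. Furter and H. Kraft, On the geometry of the automorphism groups of affine varieties, arXiv:1809.04175.

\bibitem[Fu]{Fu} J.-P. Furter, Plane polynomial automorphisms of fixed multidegree, Math. Ann. 343 (2009), 901--920.

\bibitem[KL]{KL} F. Kutzschebauch and M. Leuenberger, The Lie algebra generated by locally nilpotent derivations on a Danielewski surface, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 15 (2016), 183--207.

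\bibitem[LP]{LP} S. Lamy and P. Przytycki, Presqu'un immeuble pour le groupe des automorphismes mod\'er\'es, Ann. H. Lebesgue 4 (2021), 605--651.

\bibitem[LR]{LR} M. Leuenberger and A. Regeta, Vector fields and automorphism groups of Danielewski surfaces, Int. Math. Res. Not. IMRN 2022, no. 6, 4720--4752.

\bibitem[ML]{ML} L. Makar-Limanov, On groups of automorphisms of a class of surfaces, Israel J. Math. 69 (1990), 250--256.

\bibitem[S1]{S1} I. R. Shafarevich, On some infinite-dimensional groups, Rend. Mat. e Appl. (5) 25 (1966), 208--212.

\bibitem[S2]{S2} I. R. Shafarevich, On some infinite-dimensional groups. II, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981), 214--226.

\end{thebibliography}

\end{document}
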